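\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cP{{\mathcal P}}
\DeclareMathOperator{\grad}{grad}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}

\numberwithin{equation}{subsection}

\begin{document}

\title[Weyl sums and the size of typical fibres]
{Forms of higher degree: Weyl sums and the size of typical fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Igusa's questions on exponential sums were motivated by the
expectation that a nonsingular form of degree $d$ in $n>2d$ variables
has fibres of size $O(P^{n-d})$ on the integer points of a box of side
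$P$. Birch's theorem gives this when $n$ is exponential in $d$. We
prove the bound $P^{n-(1-\varepsilon)d}$ for the fibre through almost
every point of the box as soon as $n\geq d^{C\sqrt{\log d}}$, with $C$
depending only on $\varepsilon$. This yields a nearly optimal mean
square estimate for the Weyl sum over a set of density one, and shows
that the form represents at least $B^{1-\varepsilon}$ integers of
absolute value at most $B$. With $\binom{d+K}{K}$ variables we save an
exponent of order $d^{1-2/(K^2+K+2)}$. The results hold for all
polynomials, with $n$ replaced by the codimension of the singular
locus of the leading form.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Complete sums: Igusa's question}
Let $f$ be a polynomial over $\ZZ$ of degree $d\geq2$ in $n$
variables. Write $f_d$ for its leading form and $s$ for the dimension
of the locus $\grad f_d=0$ in $\CC^n$. Put $\cB_P=\ZZ^n\cap[-P,P]^n$
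and
$$
r_P(N):=\#\{x\in\cB_P\mid f(x)=N\}.
$$
The circle method predicts that $r_P(N)$ is $P^{n-d}$ times a product
of local densities. The convergence of this product is governed by the
complete exponential sums of $f$ modulo $p^m$. Igusa \cite{Igusa} asked
for sharp bounds on these sums, with a view to local-global principles
for nonsingular forms in $n>2d$ variables.

Much is known about the complete sums. Cluckers \cite{Cl} treats
nondegenerate quasi-homogeneous polynomials and the local sums of Denef
and Sperber. Non-rational singularities are treated in \cite{CMN}. The
decay exponent $(n-s)/d$ is conjectured in \cite{CN}, and Nguyen
\cite{Nguyen} obtains $(n-s)/(2d-2)$. So the local densities are
already under control when $n-s$ is linear in $d$. As is pointed out in
the introduction of \cite{ClSurvey}, the minor arcs are the greater
obstacle.

\subsection{Incomplete sums: the number of variables}
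Birch \cite{Birch} proves the predicted formula for forms with
$n-s>(d-1)2^d$. The factor $2^d$ comes from Weyl differencing, and the
improvements by Browning and Prendiville \cite{BP} and by Diao and
Wurzinger \cite{DW1}, \cite{DW2} remain exponential in $d$. Over
function fields, where cohomological estimates apply on the minor arcs,
Hase-Liu \cite{HL} has reached a quadratic number of variables under
suitable conditions on the field.

One consequence of the predicted formula is that $f$ takes about $P^d$
distinct values on $\cB_P$. Lower bounds for the number of values of a
form go back to Erd\H os and Mahler \cite{EM} in the binary case. We
know of no published result that gives even $P^{cd}$ values, for a fixed
$c>0$ and all nonsingular forms, with subexponentially many variables.

\subsection{Typical fibres}
We show that $n-s\geq d^{C\sqrt{\log d}}$ suffices to have
$$
r_P(f(x))\leq P^{n-(1-\varepsilon)d}
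$$
for all but $o(P^n)$ points $x\in\cB_P$, see Theorem \ref{mt1}. The
saving $(1-\varepsilon)d$ cannot be replaced by any number larger than
$d$. Theorem \ref{mt2} gives a saving of order $d^{1/2}$ with linearly
many variables, $d^{3/4}$ with quadratically many, $d^{6/7}$ with
cubically many, and so on.

This falls short of what Igusa hoped for. Our number of variables is
not linear in $d$, we lose $\varepsilon d$ in the exponent, and a
prescribed fibre such as $f=0$ may lie in the exceptional set. In
particular, we prove no Hasse principle.

\section{A dictionary}

\subsection{From fibres to Weyl sums and to sets of values}\label{dict}
For $\sigma>0$, consider the following statements as $P\to\infty$.
\begin{itemize}
\item[(a)] One has $r_P(f(x))\leq P^{n-\sigma}$ for all but $o(P^n)$
points $x\in\cB_P$.
\item[(b)] There are sets $\cA_P\subset\cB_P$ with
$\#(\cB_P\setminus\cA_P)=o(P^n)$ and
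$$
\int_0^1\Big|\sum_{x\in\cA_P}\exp(2\pi i\alpha f(x))\Big|^2d\alpha
\ll P^{2n-\sigma}.
$$
\item[(c)] For each $c>0$ and all large $P$, each $A\subset\cB_P$ with
$\#A\geq c\,\#\cB_P$ satisfies $\#f(A)>P^\sigma$.
\end{itemize}
Each of them implies all three for every smaller $\sigma$. Indeed, the
integral in (b) counts the pairs $x,y\in\cA_P$ with $f(x)=f(y)$, so (a)
implies (b). The Cauchy--Schwarz inequality on $A\cap\cA_P$ leads from
(b) to (c). Finally, on the set where $r_P(f(x))>P^{n-\sigma'}$ the
polynomial $f$ takes at most $3^nP^{\sigma'}$ values. So (c) implies (a)
for $\sigma'<\sigma$.

Let $\delta(f)$ be the supremum of the $\sigma$ for which these
statements hold. Since $r_P(N)\ll P^{n-1}$ and $|f|\ll P^d$ on $\cB_P$,
one has
\begin{equation}\label{trivial}
1\leq\delta(f)\leq\min(d,n).
\end{equation}

\subsection{From congruences to entropy}\label{ent}
All random variables below take finitely many values, and $H$ denotes
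Shannon entropy, with the natural logarithm. We use only its basic
properties, see \cite[Chapter 2]{CT}.

Let $T$ be a large integer and put $I=\ZZ\cap(T,2T]$. Let $Y$ be a
random vector in $\ZZ^R$. For a list $m=(m_1,\ldots,m_\tau)$ of positive
integers, write $Y\bmod m$ for the list of the reductions $Y\bmod m_i$.
Put $h_Y(0)=0$ and, for $\tau\geq1$,
$$
h_Y(\tau):=\frac1{T^\tau}\sum_{m\in I^\tau}H(Y\bmod m),
\qquad
\rho_Y(\tau):=h_Y(\tau)-h_Y(\tau-1).
$$
So $\rho_Y(\tau)$ is the average of $H(Y\bmod m_0\mid Y\bmod m)$ over
$m_0\in I$ and $m\in I^{\tau-1}$. Conditioning does not increase
entropy, hence $\rho_Y$ is nonincreasing and
\begin{equation}\label{concave}
\rho_Y(\tau)\leq\frac{h_Y(\tau)}{\tau}\leq\frac{H(Y)}{\tau}.
\end{equation}

\subsection{Notation}\label{notation}
Throughout, $f$, $n$, $d$, and $s$ are as in the introduction. For
$\alpha\in\NN^k$ put $|\alpha|=\alpha_1+\cdots+\alpha_k$. Let $\cP_k$ be
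the space of complex polynomials in $t_1,\ldots,t_k$ of total degree at
most $d$.

Suppose that, for each $i=1,\ldots,k$, distinct numbers
$u_{i,0},\ldots,u_{i,d}$ are given, and put
$u_\alpha=(u_{1,\alpha_1},\ldots,u_{k,\alpha_k})$. Then evaluation at the
points $u_\alpha$ with $|\alpha|\leq d$ is an isomorphism from $\cP_k$
onto $\CC^{\binom{d+k}{k}}$. Indeed, in the basis
$\prod_i\prod_{a<\alpha_i}(t_i-u_{i,a})$ its matrix is triangular with
nonzero diagonal.

\section{The main results}

\begin{theorem}\label{mt1}
For each $0<\varepsilon<1$ there exists $C$, depending only on
$\varepsilon$, such that
$$
n-s\geq d^{\,C\sqrt{\log d}}
\quad\text{implies}\quad
\delta(f)>(1-\varepsilon)d.
$$
In particular, statements {\rm (a)}, {\rm (b)}, and {\rm (c)} of
\ref{dict} then hold with $\sigma=(1-\varepsilon)d$. When $d$ is large
in terms of $\varepsilon$, one can take $C=6/\varepsilon$.
\end{theorem}

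Applying (c) with an exponent slightly larger than $(1-\varepsilon)d$,
and with $P$ a small multiple of $B^{1/d}$, gives the following.

\begin{cor}
Under the hypothesis of Theorem \ref{mt1}, and for $B$ large, $f$
represents at least $B^{1-\varepsilon}$ integers in $[-B,B]$.
\end{cor}

The second result concerns polynomially many variables.

\begin{theorem}\label{mt2}
Let $K\geq1$ be an integer and suppose that $n-s\geq\binom{d+K}{K}$.
Then
$$
\delta(f)\geq\frac1{25}\Big(\frac dK\Big)^{1-\frac{2}{K^2+K+2}}.
$$
\end{theorem}

\subsection{}
The proofs use no Weyl differencing. We suppose that $f$ takes few
values on a dense set, and restrict it to a random affine subspace. This
gives a random polynomial $X(t)$ whose reduction modulo a prime has
almost maximal entropy, by section \ref{sec:low}. On the other hand,
$X(u)\equiv X(b)\bmod(u-b)$ in each variable. Together with the divisor
bound, these congruences show that there are few possibilities for $X$,
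see Proposition \ref{count}.

These two facts alone give a contradiction only when the subspace has
dimension of order $\log d$. The main further step is Proposition
\ref{step}, which uses the same congruences a second time. Once the
dimension is $k$, each new direction divides the number of random moduli
that carry most of the information about $X$ by a factor exponential in
$k$. After about $\sqrt{\log d}$ further directions even a single modulus
carries too little information.

The use of divisors of differences is in the spirit of Gallagher's larger
sieve \cite{Gal}. The tension between occupying few residue classes and
satisfying no algebraic relation is the theme of Helfgott and Venkatesh
\cite{HV} and of Walsh \cite{Walsh}. We do not need their results.

\section{Lower bounds modulo a prime}\label{sec:low}

For $z=(z_0,\ldots,z_K)\in(\CC^n)^{K+1}$ put
$z(t)=z_0+t_1z_1+\cdots+t_Kz_K$. The next lemma is a variant of results
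on linear sections of smooth hypersurfaces by Harris, Mazur, and
Pandharipande \cite{HMP} and by Starr \cite{Starr}.

\begin{lem}\label{dominant}
If $n-s\geq\binom{d+K}{K}$, then the map $z\mapsto f(z(t))\in\cP_K$ has
surjective differential at some point.
\end{lem}

\begin{proof}
Put $N=n(K+1)$ and $R=\dim\cP_K=\binom{d+K}{K}$. Let
$W\subset\PP(\cP_K^*)\times\CC^N$ be the variety of pairs
$([\lambda],z)$ such that $\lambda$ annihilates the image of the
differential at $z$. It suffices to show that $\dim W<N$.

Fix $\lambda\neq0$. The $d$-th powers of polynomials of degree at most
one span $\cP_K$, so $\lambda(\ell^d)\neq0$ for some such polynomial
$\ell$. The fibre of $W$ over $[\lambda]$ satisfies the equations
$$
\lambda\big(\ell(t)\,(\partial_if)(z(t))\big)=0,\qquad i=1,\ldots,n.
$$
Their homogeneous parts of degree $d-1$ in $z$ are obtained by replacing
$f$ by $f_d$, and they define a cone $W_0\subset\CC^N$. By intersecting
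the projective closure of the fibre with the hyperplane at infinity, one
sees that the fibre has dimension at most $\dim W_0$.

On the $n$-dimensional linear space of the $z$ with $z(t)=\ell(t)y$ for
some $y\in\CC^n$, the equations of $W_0$ read
$\lambda(\ell^d)\grad f_d(y)=0$. So $W_0$ meets this space in dimension
$s$. As $W_0$ is a cone, $\dim W_0\leq N-n+s$. Hence
$\dim W\leq R-1+N-(n-s)<N$.
\end{proof}

\begin{prop}\label{lower}
Let $\Phi:\ZZ^N\to\ZZ^R$ be given by integer polynomials of degree at
most $d$, with differential of rank $R$ at some complex point. Fix
$0<\eta\leq1/4$ and $C_0>0$, and put $Z=\lfloor T^\eta\rfloor$. Let $z$
be a random vector in $\ZZ^N$ which, for each prime $p\in(\sqrt Z,Z]$,
lies in any given residue class modulo $p$ with probability at most
$C_0p^{-N}$. Then, for $T$ large in terms of $\Phi$, $\eta$, and $C_0$,
$$
h_{\Phi(z)}(1)\geq\frac\eta5\,R\log T.
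$$
\end{prop}

\begin{proof}
Let $J$ be a nonzero $R\times R$ minor of the Jacobian matrix of $\Phi$,
and let $p\in(\sqrt Z,Z]$ be prime. For $T$ large, $J$ is nonzero modulo
$p$, so $p$ divides $J(z)$ with probability $O(1/p)$. Fix the $N-R$
variables that do not index the minor and apply B\'ezout's theorem. This
shows that each fibre of $\Phi$ in $\FF_p^N$ contains at most
$d^Rp^{N-R}$ points with $J\neq0$. So, given that $p\nmid J(z)$, each
value of $\Phi(z)\bmod p$ has probability $O(p^{-R})$. It follows that
$$
H(\Phi(z)\bmod p)\geq R\log p-O(1)\geq\frac\eta2R\log T-O(1).
$$
The same lower bound holds modulo every multiple of $p$.

The sum of $1/p$ over our primes tends to $\log2$, and $Z^2=o(T)$. By
inclusion and exclusion, the proportion of $m\in I$ divisible by one of
these primes is at least $\log2-\frac12(\log2)^2-o(1)$. For $T$ large this
exceeds $0.45$. Since $0.45/2>1/5$, the proposition follows.
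\end{proof}

\section{Polynomials with many values in a small set}

\begin{prop}\label{count}
Fix an integer $k\geq1$ and positive numbers $\beta$, $c$, $B$, and put
$j=\lfloor\beta\rfloor$. Let $\Gamma\subset\ZZ\cap[-T^B,T^B]$ have at
most $T^\beta$ elements. Then, for $T$ large, the number of
$X\in\cP_k\cap\ZZ[t]$ with $X(t)\in\Gamma$ for at least $cT^k$ points
$t\in I^k$ is
$$
O\Big(T^{\beta\binom{j+k}{k}}\Big).
$$
The constants depend only on $d$, $k$, $\beta$, $c$, and $B$.
\end{prop}

\begin{proof}
Choose $u_{i,a}\in I$ uniformly and independently, for $1\leq i\leq k$
and $0\leq a\leq d$, and define $u_\alpha$ as in \ref{notation}. Call the
array $u$ \emph{adapted} to $X$ if the following conditions hold.
\begin{itemize}
\item[(i)] For each $i$, the numbers $u_{i,0},\ldots,u_{i,d}$ are
distinct.
\item[(ii)] One has $X(u_\alpha)\in\Gamma$ for all
$\alpha\in\{0,\ldots,d\}^k$.
\item[(iii)] For $j<|\alpha|\leq d$, no element of $\Gamma$ other than
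$X(u_\alpha)$ is congruent to $X(u_\alpha)$ modulo all the $|\alpha|$
numbers $u_{i,\alpha_i}-u_{i,a}$ with $1\leq i\leq k$ and
$0\leq a<\alpha_i$.
\end{itemize}

Let $X$ be one of the polynomials to be counted. Condition (i) fails with
probability $O(1/T)$. By H\"older's inequality, applied once in each
coordinate, (ii) holds with probability at least $c_1:=c^{(d+1)^k}$.

For (iii), fix $\alpha$ with $j<|\alpha|\leq d$, and fix a value of
$u_\alpha$ with $X(u_\alpha)\in\Gamma$. For each other $\gamma\in\Gamma$,
the nonzero integer $\gamma-X(u_\alpha)$ has at most $T^{o(1)}$ divisors.
The $|\alpha|$ variables $u_{i,a}$ with $a<\alpha_i$ are still uniform
and independent. So (iii) fails at $\alpha$ with conditional probability
at most $T^{\beta-|\alpha|+o(1)}$, which tends to zero because
$|\alpha|\geq j+1>\beta$. Hence, for $T$ large, $u$ is adapted to $X$
with probability at least $c_1/2$.

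Now fix $u$. Suppose that it is adapted to both $X$ and $X'$, and that
$X(u_\alpha)=X'(u_\alpha)$ for $|\alpha|\leq\min(j,d)$. We show by
induction on $|\alpha|$ that this equality holds for all
$|\alpha|\leq d$. Let $\alpha'$ arise from $\alpha$ by replacing
$\alpha_i$ by some $a<\alpha_i$. Then, modulo $u_{i,\alpha_i}-u_{i,a}$,
$$
X'(u_\alpha)\equiv X'(u_{\alpha'})=X(u_{\alpha'})\equiv X(u_\alpha).
$$
Since $X'(u_\alpha)\in\Gamma$, condition (iii) gives
$X'(u_\alpha)=X(u_\alpha)$. By \ref{notation}, $X=X'$.

So each $u$ is adapted to at most $T^{\beta\binom{j+k}{k}}$ polynomials.
Counting the adapted pairs $(u,X)$ in two ways finishes the proof.
\end{proof}

We will need that a dense set has nearly the same density on parallel
lines that are close to each other. For a finite set $A\subset\ZZ^n$ and
$x,v\in\ZZ^n$, put
$$
g_v(x):=\frac1T\,\#\{t\in I\mid x+tv\in A\}.
$$
The following lemma rests on a standard argument of Vinogradov.

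\begin{lem}\label{shift}
For each $0<\zeta<1$ there are positive integers $q$ and $C_1$, depending
only on $n$ and $\zeta$, with the following property. For all integers
$T,V\geq C_1$, all finite $A\subset\ZZ^n$, and all $y\in\ZZ^n$ with
$\max_i|y_i|\leq TV/C_1$,
$$
\frac1{V^n}\sum_{v\in\{1,\ldots,V\}^n}\ \sum_{x\in\ZZ^n}
\big(g_v(x+qy)-g_v(x)\big)^2\leq\zeta\,\#A.
$$
\end{lem}

\begin{proof}
Take $q=\lfloor32/\zeta\rfloor!$. For $\xi\in(\RR/\ZZ)^n$, let $\mu(\xi)$
be the average over $v$ of
$|T^{-1}\sum_{t\in I}\exp(2\pi i\,t\,v\cdot\xi)|^2$. By Parseval's
identity it suffices to prove, for all $\xi$, that
\begin{equation}\label{mult}
|\exp(2\pi i\,q\,y\cdot\xi)-1|^2\mu(\xi)\leq\zeta.
\end{equation}
We may suppose that $\mu(\xi)>\zeta/4$.

Let $\theta$ be a coordinate of $\xi$, and write $\|\cdot\|$ for the
distance to the nearest integer. Expanding the square and summing over
$v$ shows that $\mu(\xi)$ is at most the average over $t,t'\in I$ of
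$\min\big(1,(2V\|(t-t')\theta\|)^{-1}\big)$. So at least $\zeta T/8$
integers $w\in(-T,T)$ satisfy $\|w\theta\|\leq\omega$, where
$\omega=4/(\zeta V)$. For $T$ large, two of them differ by some $a$ with
$1\leq a\leq32/\zeta$. Then $\varphi:=\|a\theta\|\leq2\omega$.

Suppose that $\varphi>0$. Along a residue class modulo $a$, the points
$w\theta$ move in steps of length $\varphi$. If the class has $N_0$
elements in $(-T,T)$, these points make at most $N_0\varphi+2$ passages
through $[-\omega,\omega]$ modulo $1$. Each passage contains at most
$2\omega/\varphi+1\leq4\omega/\varphi$ points. Summing over the classes
gives
$$
\zeta T/8\leq8\omega T+8a\omega/\varphi.
$$
For $V$ large this yields $\varphi\ll_\zeta1/(TV)$, a bound which also
holds if $\varphi=0$.

Since $a$ divides $q$, each coordinate $\theta$ of $\xi$ satisfies
$\|q\theta\|\ll_\zeta1/(TV)$. This implies (\ref{mult}) when $C_1$ is
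large enough.
\end{proof}

\section{Reducing the number of moduli}

In the next proposition, $\tau-1$ exact values of a polynomial supply
$\tau-1$ random congruences for each of $L$ other values. The gain comes
from the fact that the entropy of the exact values is paid only once, and
not $L$ times.

\begin{prop}\label{step}
Fix positive integers $R$, $L$, $\tau$, $\tau'$. Let $Y(t)$ be a random
vector in $\ZZ[t]^R$, with $t$ a single variable, and put
$W=(Y(0),\ldots,Y(L-1))$. Then, as $T\to\infty$ and uniformly in $Y$,
$$
\rho_W(\tau')\leq\frac{\tau}{\tau'}\max_{u\in I}H(Y(u))
+\sum_{b=0}^{L-1}\rho_{Y(b)}(\tau)+o(1).
$$
\end{prop}

\begin{proof}
Suppose that $T\geq L$. Fix $u\in I^{\tau-1}$ and $m\in I^{\tau'}$, and
put $U=(Y(u_1),\ldots,Y(u_{\tau-1}))$. Write $u-b$ for the list of the
numbers $u_a-b$. Since $Y(b)\equiv Y(u_a)\bmod(u_a-b)$, the variable $U$
determines $Y(b)\bmod(u-b)$ for each $b$. Hence
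\begin{align*}
H(W\bmod m)&\leq H(U)+\sum_{b=0}^{L-1}\sum_{i=1}^{\tau'}
H\big(Y(b)\bmod m_i\mid U\big)\\
&\leq\tau\max_{u_0\in I}H(Y(u_0))\\
&\qquad+\sum_{b=0}^{L-1}\sum_{i=1}^{\tau'}
H\big(Y(b)\bmod m_i\mid Y(b)\bmod(u-b)\big).
\end{align*}
Average over $u$ and $m$. The distribution of $u-b$ is at total variation
distance at most $\tau L/T$ from the uniform distribution on
$I^{\tau-1}$, and each conditional entropy is at most $R\log(2T)$. So the
term with indices $b$ and $i$ has average $\rho_{Y(b)}(\tau)+o(1)$. The
left hand side has average $h_W(\tau')$. Divide by $\tau'$ and use
(\ref{concave}).
\end{proof}

\section{A criterion}

Both main theorems follow from the next proposition by a choice of
parameters.

\begin{prop}\label{crit}
Let $k\geq1$, $\kappa\geq0$, and $L\geq1$ be integers with
$D:=d-\kappa(L-1)\geq0$. Put $K=k+\kappa$ and suppose that
$n-s\geq\binom{d+K}{K}$. Let $\beta>0$ and $0<\eta\leq1/4$, put
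$j=\lfloor\beta\rfloor$, and define
$$
R_l=L^l\binom{D+k}{k},\qquad
w_l=\frac{\beta}{R_l}\binom{j+k+l}{k+l}\qquad(0\leq l\leq\kappa).
$$
Suppose that there are positive integers $\tau_0,\ldots,\tau_\kappa$ with
$\tau_\kappa=1$ and
\begin{equation}\label{cond}
\frac{w_0}{\tau_0}+\sum_{l=0}^{\kappa-1}
\frac{\tau_l}{\tau_{l+1}}\cdot\frac{w_l}{L}<\frac\eta5.
\end{equation}
Then $\delta(f)\geq\beta/(1+\eta)$.
\end{prop}

\begin{proof}
Let $0<\sigma<\beta/(1+\eta)$ and suppose that (c) of \ref{dict} fails.
Then there is $c>0$ such that, along a sequence $P\to\infty$, there are
sets $A\subset\cB_P$ with $\#A\geq c\,\#\cB_P$ for which $\Gamma:=f(A)$
has at most $P^\sigma$ elements. Put
$$
T=\lceil P^{\sigma/\beta}\rceil,\qquad Z=\lfloor T^\eta\rfloor,\qquad
V=\lfloor Z\log T\rfloor.
$$
Then $\#\Gamma\leq T^\beta$, $TZ=o(TV)$, and $TV=o(P)$. Moreover $P$ and
the elements of $\Gamma$ are bounded by a fixed power of $T$.

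Choose $\zeta'>0$ so small that (\ref{cond}) still holds when each $w_l$
is replaced by $w_l':=w_l+\zeta'$. Let $\zeta>0$ be a small constant, to
be fixed below, and let $q$ be given by Lemma \ref{shift}.

\smallskip
\emph{The random polynomial.} Choose uniformly and independently
$$
z_0\in\cB_P,\qquad z_1\in\{1,\ldots,V\}^n,\qquad
z_2,\ldots,z_K\in q\{1,\ldots,Z\}^n.
$$
Since $TV=o(P)$, the expectation of $g_{z_1}(z_0)$ is at least $c-o(1)$.
So the event $E$ that $g_{z_1}(z_0)\geq c/2$ has probability at least
$c/3$ for $P$ large. Put $X(t)=f(z(t))$. All entropies below refer to the
distribution of $z$ conditioned on $E$.

\smallskip
\emph{The entropy of a slice.} For $0\leq l\leq\kappa$ and
$a\in\{0,\ldots,2T\}^{\kappa-l}$, put
$$
X_{l,a}(t_1,\ldots,t_{k+l}):=X(t_1,\ldots,t_{k+l},a).
$$
We claim that, for $\zeta$ small enough and $P$ large, and for all $l$ and
$a$,
\begin{equation}\label{slice}
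H(X_{l,a})\leq w_l'R_l\log T.
\end{equation}

The proportion of points of $I^{k+l}$ at which $X_{l,a}$ takes a value in
$\Gamma$ is at least the average $G$ of
$g_{z_1}(z_0+t_2z_2+\cdots+t_Kz_K)$. Here $t_2,\ldots,t_{k+l}$ run over
$I$ and the remaining coordinates are given by $a$. Each of these shifts
of $z_0$ has the form $qy$ with $\max_i|y_i|\leq2KTZ$, and is independent
of $z_0$ and $z_1$. By Lemma \ref{shift} and the Cauchy--Schwarz
inequality, the unconditioned expectation of $(G-g_{z_1}(z_0))^2$ is at
most $\zeta$. So, given $E$, the probability that $G<c/4$ is at most
$48\zeta/c^3$.

When $G\geq c/4$, Proposition \ref{count} confines $X_{l,a}$ to a set of
size $O(T^{w_lR_l})$. In all cases, for $P$ large, $X_{l,a}$ lies in a set
of size $T^{B'}$ with $B'$ independent of $\zeta$, since its coefficients
are bounded by a fixed power of $T$. Thus
$$
H(X_{l,a})\leq\big(w_lR_l+48\zeta c^{-3}B'\big)\log T+O(1).
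$$
Fix $\zeta$ with $48\zeta c^{-3}B'<\zeta'$. Then (\ref{slice}) follows.

\smallskip
\emph{The induction.} Put
$$
\Omega_l=\{\alpha\in\NN^k\mid|\alpha|\leq D\}\times\{0,\ldots,L-1\}^l.
$$
This set has $R_l$ elements. Let $Y_{l,a}\in\ZZ^{R_l}$ be the vector of
values of $X_{l,a}$ on $\Omega_l$. It is a function of $X_{l,a}$, so its
entropy also satisfies the bound (\ref{slice}). We show by induction on
$l$ that, uniformly in $a$,
\begin{equation}\label{induct}
\frac{\rho_{Y_{l,a}}(\tau_l)}{R_l\log T}\leq\frac{w_0'}{\tau_0}
+\sum_{i=0}^{l-1}\frac{\tau_i}{\tau_{i+1}}\cdot\frac{w_i'}{L}+o(1).
\end{equation}
For $l=0$ this follows from (\ref{concave}) and (\ref{slice}).

Let $l<\kappa$ and $a\in\{0,\ldots,2T\}^{\kappa-l-1}$. The coordinates of
$Y_{l,(t,a)}$ are integer polynomials in $t$, and $Y_{l+1,a}$ consists of
the vectors $Y_{l,(b,a)}$ with $0\leq b<L$. Proposition \ref{step} and
(\ref{slice}) give
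$$
\rho_{Y_{l+1,a}}(\tau_{l+1})\leq
\frac{\tau_l}{\tau_{l+1}}\,w_l'R_l\log T
+\sum_{b=0}^{L-1}\rho_{Y_{l,(b,a)}}(\tau_l)+o(1).
$$
Dividing by $R_{l+1}\log T=LR_l\log T$ gives (\ref{induct}) for $l+1$.

\smallskip
\emph{The contradiction.} For $l=\kappa$ there is a single vector $Y$,
namely the vector of values of $X$ on $\Omega_\kappa$. Since
$\tau_\kappa=1$ and $\rho_Y(1)=h_Y(1)$, inequality (\ref{induct}) and the
choice of $\zeta'$ show that, for $P$ large,
\begin{equation}\label{toosmall}
h_Y(1)<\frac\eta5\,R_\kappa\log T.
\end{equation}

By the definition of $D$, the set $\Omega_\kappa$ is contained in
$\{\alpha\in\NN^K\mid|\alpha|\leq d\}$. So evaluation on $\Omega_\kappa$
maps $\cP_K$ onto $\CC^{R_\kappa}$, by \ref{notation}. By Lemma
\ref{dominant}, $Y=\Phi(z)$ for a polynomial map $\Phi$, independent of
$P$, whose differential has rank $R_\kappa$ somewhere.

For $P$ large, a prime $p\in(\sqrt Z,Z]$ does not divide $q$. Each of the
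$N=n(K+1)$ coordinates of $z$ then lies in a given class modulo $p$ with
unconditioned probability at most $2/p$. Given $E$, each class of $z$
modulo $p$ thus has probability at most $(3/c)(2/p)^N$. Proposition
\ref{lower} applies and contradicts (\ref{toosmall}).
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{mt1}]
Put $\eta=\varepsilon/4$ and $\beta=(1-3\eta)d$. Then
$\beta/(1+\eta)>(1-\varepsilon)d$, so it suffices to verify the
hypotheses of Proposition \ref{crit}.

First let $d$ be large in terms of $\varepsilon$. Take
$$
\kappa=\lceil\sqrt{\log d}\,\rceil,\qquad k=\lceil\kappa/\eta\rceil,\qquad
L=\lfloor\eta d/\kappa\rfloor+1,\qquad\tau_l=3^{\kappa(\kappa-l)}.
$$
Then $D\geq(1-\eta)d$, $kL\geq d$, and $\tau_0\geq d$. As $d$ is large,
also $k\leq\eta d$. Hence
$$
w_0=\beta\prod_{i=1}^k\frac{j+i}{D+i}\leq d(1-2\eta)^k\leq d\,e^{-2\kappa}
$$
and
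$$
\frac{w_{l+1}}{w_l}=\frac{j+k+l+1}{(k+l+1)L}\leq\frac{j+k}{kL}\leq1.
$$
Since $d/L\leq\kappa/\eta$, the left hand side of (\ref{cond}) is at most
$$
e^{-2\kappa}\Big(1+\frac{\kappa^2\,3^\kappa}{\eta}\Big).
$$
This tends to zero as $d\to\infty$, because $3<e^2$. Finally,
$k+\kappa\leq5\kappa/\varepsilon+1$, so that for $d$ large
$$
\binom{d+k+\kappa}{k+\kappa}\leq(d+1)^{k+\kappa}
\leq d^{(6/\varepsilon)\sqrt{\log d}}.
$$

There remain finitely many degrees $d\geq2$ for each $\varepsilon$. For
these, take $\kappa=0$, $L=\tau_0=1$, and $k=\lceil5d^2/\eta\rceil$. Since
$D=d$ and $j\leq d-1$, one has $w_0\leq d^2/(d+k)<\eta/5$. The required
value of $n-s$ is then bounded in terms of $\varepsilon$, and these
degrees are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
Put $\nu=(K^2+K+2)/2$ and take
$$
k=1,\qquad\kappa=K-1,\qquad\eta=\frac14,\qquad L=\lfloor d/K\rfloor+1.
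$$
Then $D+1\geq L$. Put $M=\lceil L^{1/\nu}\rceil$ and $\beta=L/(10M)$.
Since $M\leq2L^{1/\nu}$,
$$
\frac{\beta}{1+\eta}\geq\frac{L^{1-1/\nu}}{25}
\geq\frac1{25}\Big(\frac dK\Big)^{1-1/\nu}.
$$
If $\beta<1$, the theorem follows from (\ref{trivial}). Otherwise
$j+1\leq2\beta$, and
$$
w_l\leq\beta\Big(\frac{j+1}{L}\Big)^{l+1}\leq\frac L2\,(5M)^{-l-2}.
$$
Put $\tau_\kappa=1$ and $\tau_l=M^{l+2}\tau_{l+1}$ for $l<\kappa$. Then
$\tau_0=M^{\nu-2}$. As $L\leq M^\nu$, the left hand side of (\ref{cond})
is at most
$$
\frac1{50}+\frac12\sum_{l\geq0}5^{-l-2}=\frac9{200}<\frac1{20}=\frac\eta5.
$$
Proposition \ref{crit} now gives the theorem.
\end{proof}

\end{document}
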